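# The weight–monodromy conjecture and semistable reduction in large residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $n$ and $d$. We prove that, for all but finitely many primes $p$, every smooth projective variety of dimension $n$ and degree $d$ over every finite extension of $\mathbb Q_p$ satisfies the weight–monodromy conjecture and independence of $\ell$, including $\ell=p$. In the same asymptotic sense we prove semistable reduction and resolution of arithmetic schemes in all dimensions. At the remaining primes we prove the weight–monodromy conjecture for $\ell\ne p$ near the locus of good reduction. The method is Schoutens's transfer from equal to mixed characteristic through ultraproducts of valuation rings.

## 1. Introduction

### 1.1. The conjectures

Let $K$ be a local field with residue field $k=\mathbb F_q$ of characteristic $p$ and Weil group $W_K$. Let $X$ be smooth and projective over $K$. For $\ell\neq p$, let $H^i_\ell(X)$ be the Weil–Deligne representation attached to $H^i(X_{\bar K},\mathbb Q_\ell)$. For $\ell=p$, define it by Fontaine's functor [F] if $K$ has characteristic $0$, and by rigid cohomology [LP] otherwise. Let $M$ denote the monodromy filtration.

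**(WM)** Every eigenvalue of a geometric Frobenius element on $\operatorname{gr}^M_jH^i_\ell(X)$ is a $q$-Weil number of weight $i+j$.

**(Ind)** For every $\sigma\in W_K$, the trace of $\sigma$ on $\operatorname{gr}^M_jH^i_\ell(X)$ is a rational number independent of $\ell$, including $\ell=p$.

The first is Deligne's weight–monodromy conjecture [D1], extended to $\ell=p$ by Jannsen. The second is Fontaine's compatibility conjecture [F], up to Frobenius semisimplification.

### 1.2. Previous results

In equal characteristic, (WM) is due to Deligne [D2], Terasoma and T. Ito [I1]. The case $\ell=p$ and (Ind) are in [LP, CL].

In mixed characteristic both conjectures are open from dimension three on. Besides good reduction, abelian varieties and certain Shimura varieties, the principal known cases of (WM) are:

- surfaces, by Rapoport–Zink and de Jong [RZ, dJ], with (Ind) due to T. Saito [Sa];
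- certain threefolds and $p$-adically uniformized varieties, by T. Ito [I2];
- set-theoretic complete intersections in toric varieties, by Scholze [Sc], and by Binda–Kato–Vezzani [BKV] for $\ell=p$;
- hyper-Kähler varieties, by K. Ito and Zou [IZ].

Wear extended Scholze's method to complete intersections in abelian varieties. Hansen and Zavyalov [HZ] proved a local version for nearby cycles.

Resolution of singularities in mixed characteristic is known in dimension at most three [CP]. Semistable reduction is known for curves, and in general only after an alteration [dJ]. For bounded degree and large $p$, resolution was known for varieties *over a field* [AdJ, BGMW], and stable reduction for canonically polarized surfaces [B+].

### 1.3. New results

A closed subscheme of $\mathbb P^c_K$ has *complexity at most $c$* if it is the zero scheme of forms of degree $c$. Any scheme cut out by forms of degree at most $c$ in a projective space of dimension at most $c$ is of this kind. Nothing is assumed about the coefficients. Below, smooth schemes of bounded complexity are nonempty and equidimensional.

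**Theorem 1.** *For every $c$ there is an integer $p_0(c)$ with the following property. Let $p>p_0(c)$, let $K/\mathbb Q_p$ be finite with residue field $k$, and let $X/K$ be smooth of complexity at most $c$.*

(a) *There is a smooth projective $X'$ over $K'=k((t))$ such that, for all $i$ and all $\ell\ne p$, the groups $H^i(X_{\bar K},\mathbb Z_\ell)$ and $H^i(X'_{\bar K'},\mathbb Z_\ell)$ are tamely ramified and are isomorphic as modules over the common tame Galois group.*

(b) *$X$ satisfies (WM) for every $\ell$, including $\ell=p$, and satisfies (Ind).*

**Corollary 2.** *Fix $n$ and $d$. For all but finitely many $p$, (WM) and (Ind) hold for all the following smooth, geometrically connected, projective $n$-folds over finite extensions of $\mathbb Q_p$:*

- *those of degree at most $d$ in some projective space;*
- *all Fano $n$-folds;*
- *those with $K_X$ ample and $K_X^n\le d$.*

*Proof.* A smooth $n$-fold of degree $d$ spans a linear space of dimension less than $n+d$, and is cut out as a scheme by forms of degree $d$ [Mu]. The other two cases reduce to this one, because a fixed multiple of $\mp K_X$ gives an embedding of bounded degree [KMM, Ko]. ∎

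**Theorem 3.** *Let $V$ be any discrete valuation ring in which $p_0(c)!$ is invertible. Let $X$ be smooth of complexity at most $c$ over its fraction field.*

(a) *$X$ has a regular, projective, log smooth model over $V$ whose reduced special fibre is a strict normal crossings divisor. The embedding of $X$ extends to a morphism from this model to $\mathbb P^c_V$.*

(b) *There is an $e_0\geq 1$, depending on $X$, such that $X$ has a projective strictly semistable model over every extension of $V$ with ramification index divisible by $e_0$.*

**Theorem 4.** *For every $c$ there is a $p_1(c)$ with the following property. Let $S$ be a Dedekind scheme of generic characteristic $0$ on which $p_1(c)!$ is invertible. Let $\mathcal Z\subset\mathbb P^c_S$ be an integral closed subscheme, flat over $S$, whose generic fibre has complexity at most $c$. Then there is a proper birational morphism from a regular scheme to $\mathcal Z$ which is an isomorphism over the smooth locus of the generic fibre.*

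The last result holds at every prime. Let $\mathrm{Hilb}$ be the Hilbert scheme of $\mathbb P^c_{\mathbb Z_p}$ for a polynomial $Q$. Let $\Sigma\subset\mathrm{Hilb}$ be the reduced closed locus of non-smooth fibres. A smooth $X\subset\mathbb P^c_K$ with Hilbert polynomial $Q$ defines an $\mathcal O_K$-point of $\mathrm{Hilb}$. Let $\delta(X)$ be the valuation of the pullback of the ideal of $\Sigma$, normalized by $v(p)=1$. Thus $\delta(X)=0$ exactly when the closure of $X$ is smooth over $\mathcal O_K$.

**Theorem 5.** *Fix $c$, $Q$ and primes $\ell\neq p$. There is an $\varepsilon>0$ such that (WM) holds for $H^*_\ell(X)$, over any finite extension of $\mathbb Q_p$, whenever $\delta(X)<\varepsilon$.*

**Scope.** A fixed variety over a number field has good reduction at almost all primes. Theorem 1 is a different statement: its bound is independent of $K$ and of the coefficients, so it covers every degeneration of the given complexity.

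I do not prove (WM) or (Ind) at all primes, and $p_0(c)$ is not explicit. Exceptional primes are unavoidable in Theorem 1(a), as the wildly ramified scheme $x^p=p$ shows.

### 1.4. Method

Schoutens [S] proves homological conjectures in large residue characteristic as follows. Counterexamples of bounded complexity have a restricted ultraproduct, which is finitely presented over a valuation ring containing $\mathbb Q$. By the Ax–Kochen–Ershov principle, this object also has approximations over the rings $k[[t]]$, where the conjectures are known.

Galois representations are not first-order objects, so we need a transfer that retains more information. We use the ultraproduct to place $X$ in a family over a base that is smooth over $\mathbb Z$ and has normal crossings boundary. We then replace the point defining $X$ by a $k[[t]]$-point with the same logarithmic reduction.

This geometric form of the Ax–Kochen–Ershov step follows Denef [De]. That cohomology depends only on the logarithmic special fibre goes back to Hyodo–Kato and Nakayama [Na]. It was used in [CL] to move curves to equal characteristic.

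## 2. The ultraproduct argument

All log schemes and their fibre products are fine and saturated [K1].

A *coordinate ring* is an étale $\mathbb Z[T_1,\dots,T_m]$-algebra $A$ together with an integer $r\le m$. Put
$$T=T_1\cdots T_r,\qquad B=\operatorname{Spec}A,\qquad U=\operatorname{Spec}A[1/T].$$
Give $B$ the log structure generated by $T_1,\dots,T_r$.

A *family* over $A$ is a log smooth $\mathcal Y\to B$ with a projective $B$-morphism $\mathcal Y\to\mathbb P^c_B$, subject to one condition: $\mathcal Y_U$ has trivial log structure and is a closed subscheme of $\mathbb P^c_U$. In particular $\mathcal Y_U\to U$ is smooth.

If $V$ is a domain and $\phi:A\to V$ satisfies $\phi(T)\neq0$, let $Y_\phi$ be the resulting fibre of $\mathcal Y_U$ over $\operatorname{Frac}V$.

We use the following case of a characteristic zero theorem of Abramovich, Temkin and Włodarczyk [ATW, Theorems 1.2.12 and 1.2.14].

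> **Relative desingularization.** Let $B_1$ be a smooth $\mathbb Q$-variety. Let $Z_1\subset\mathbb P^c_{B_1}$ be closed and flat over $B_1$, with smooth equidimensional generic fibre. Then there are a blow-up $B_2\to B_1$, carrying a log regular log structure, and a log smooth $\mathcal Y_2\to B_2$, such that $\mathcal Y_2$ is a blow-up of $Z_1\times_{B_1}B_2$. Over a dense open subset of $B_2$, the latter blow-up is an isomorphism and the log structures are trivial.

**Proposition 2.1.** *For every $c$ there is a $p_0(c)$ with the following property. Let $V$ be a discrete valuation ring in which $p_0(c)!$ is invertible, and let $X$ be smooth of complexity at most $c$ over $\operatorname{Frac}V$. Then $X=Y_\phi$ for some family over some coordinate ring $A$, and some $\phi:A\to V$ with $\phi(T)\ne0$.*

*Proof.* Otherwise, for every $w\geq1$ there is a counterexample $(V_w,X_w)$ with $w!$ invertible in $V_w$. Fix a non-principal ultrafilter on the indices. The ultraproduct $\mathfrak O$ of the $V_w$ is a valuation ring containing $\mathbb Q$. Its fraction field $F$ is the ultraproduct of their fraction fields.

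*Step 1: the restricted ultraproduct.* Each $X_w$ is cut out by $s=\binom{2c}{c}$ forms $f_{1,w},\dots,f_{s,w}$ of degree $c$. Their coefficientwise ultraproducts are forms $f_1,\dots,f_s$ over $F$. Let $F_0\subset F$ be the field generated by their coefficients, and let $X_0\subset\mathbb P^c_{F_0}$ be their zero scheme.

Almost all $X_w$ have the same dimension $n$. In the affine space of coefficients over $\mathbb Z$, the locus where the zero scheme is nonempty and smooth of pure dimension $n$ is constructible [EGA, §9]. By Łoś's theorem, $X_0$ has these properties.

*Step 2: a family over $\mathbb Q$.* By Hironaka's theorem, $F_0$ has a smooth projective model $B_1$ over $\mathbb Q$ on which the rational map to the Hilbert scheme defined by $X_0$ is a morphism. Apply relative desingularization to the resulting flat family.

Choose a dense open $U_2\subset B_2$ over which the log structures are trivial, the coefficients of the $f_j$ are regular, and $\mathcal Y_2$ is the zero scheme of the $f_j$. Choose a projective birational $B_3\to B_2$ such that $B_3$ is smooth and the preimage of $B_2\setminus U_2$ is the support of a strict normal crossings divisor $D$.

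Give $B_3$ the log structure of $D$. Then $B_3\to B_2$ is a morphism of log schemes, because the log structure of $B_2$ is trivial on $U_2$. Pull $\mathcal Y_2$ back to $B_3$.

*Step 3: spreading out.* By the valuative criterion, the generic point $\operatorname{Spec}F\to B_3$ extends to $\operatorname{Spec}\mathfrak O\to B_3$. This map factors through an affine open set with étale coordinates $T_1,\dots,T_m$ in which $D$ has equation $T_1\cdots T_r=0$.

All our data over this open set are of finite presentation, so they spread out after inverting an integer. For log structures and log smoothness, this follows from [Ol]: the stack of log structures is locally of finite presentation, and log smoothness is smoothness of the classifying map.

We obtain a coordinate ring $A$, an injection $\phi:A\to\mathfrak O$, and a family $\mathcal Y$. The scheme $\mathcal Y_U$ is cut out by forms over $A[1/T]$ which $\phi$ sends to $f_1,\dots,f_s$.

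*Step 4: approximations.* Since $A$ is finitely presented over $\mathbb Z$, the map $\phi$ is an ultraproduct of homomorphisms $\phi_w:A\to V_w$, defined for almost all $w$. By Łoś's theorem, for almost all $w$ we have $\phi_w(T)\ne0$, and $\phi_w$ sends the equations of $\mathcal Y_U$ to the $f_{j,w}$. Hence $X_w=Y_{\phi_w}$, a contradiction. ∎

This $p_0(c)$ is the bound in Theorems 1 and 3.

Let $V$ have uniformizer $\pi$ and residue field $k$. Given $\phi:A\to V$ with $\phi(T)\neq 0$, write
$$\phi(T_j)=u_j\pi^{a_j},\qquad u_j\in V^\times,\quad j\le r.$$
We say that $\phi':A\to k[[t]]$ *matches* $\phi$ if both induce the same map $A\to k$ and $\phi'(T_j)=\bar u_jt^{a_j}$ for $j\le r$.

**Lemma 2.2.** *A matching $\phi'$ exists.*

*Proof.* Send $T_j$ to $\bar u_jt^{a_j}$ for $j\le r$, and to the residue of $\phi(T_j)$ for $j>r$. Modulo $t$, this map on $\mathbb Z[T_1,\dots,T_m]$ agrees with the reduction $\bar\phi:A\to k$. Since $A$ is étale over this polynomial ring and $k[[t]]$ is complete, the map extends to a lift of $\bar\phi$. ∎

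## 3. Cohomology for $\ell\ne p$

Let $k$ be finite of characteristic $p$, and put $\hat{\mathbb Z}'(1)=\varprojlim_{p\nmid e}\mu_e(\bar k)$. We recall Abhyankar's lemma [SGA1, XIII, 5.2–5.3].

> Let $R$ be a regular henselian local ring with residue field $k$. Let $(T_j)_{j\in J}$ be part of a regular system of parameters. Every finite étale cover of $\operatorname{Spec}R[1/\prod_J T_j]$ that is tamely ramified along the divisors $T_j=0$ splits after base change to
> $$R_\infty=R^{\rm sh}[\,T_j^{1/e}: j\in J,\ p\nmid e\,].$$
> The tame fundamental group is therefore $\Pi=\hat{\mathbb Z}'(1)^J\rtimes G_k$.

In particular, compatible roots $\pi^{1/e}$ of a uniformizer identify the tame Galois group of any local field with residue field $k$ with
$$\Gamma=\hat{\mathbb Z}'(1)\rtimes G_k.$$

**Proposition 3.1.** *Let $K/\mathbb Q_p$ be finite, and let $\phi':A\to k[[t]]$ match $\phi:A\to\mathcal O_K$. For $\ell\ne p$, the geometric $\mathbb Z_\ell$-cohomology groups of $Y_\phi$ and $Y_{\phi'}$ are tamely ramified and isomorphic as $\Gamma$-modules.*

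*Proof.* Both $\mathcal O_K$ and $k[[t]]$ are $W(k)$-algebras. Let $R$ be the completion of $A\otimes W(k)$ at the kernel of the common surjection onto $k$. Then $\phi$ and $\phi'$ extend to $R$.

The ring $R$ is a power series ring over $W(k)$. Put $J=\{j\le r:a_j>0\}$. The $T_j$ with $j\in J$ can be taken among the variables, and the other $T_j$ with $j\le r$ are units.

The divisors $T_j=0$ have generic points of characteristic $0$. So *every* finite étale cover of $\operatorname{Spec}R[1/T]$ is tame. By smooth and proper base change, the $i$-th higher direct image of $\mathbb Z/\ell^\nu$ for the family over $R[1/T]$ is locally constant. It therefore corresponds to a $\Pi$-module $E_\nu$.

Choose compatible roots $\bar u_j^{1/e}\in\bar k$ for $p\nmid e$. Let $u_j^{1/e}\in K^{\rm ur}$ be the roots of $u_j$ lifting them. Extend $\phi$ and $\phi'$ to $R_\infty$ by the identity on $\bar k$ and by
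$$T_j^{1/e}\mapsto u_j^{1/e}\pi^{a_j/e},\qquad T_j^{1/e}\mapsto\bar u_j^{1/e}t^{a_j/e},$$
respectively.

These formulas show that $G_K\to\Pi$ and $G_{k((t))}\to\Pi$ both factor through $\Gamma$, and that both induce
$$\rho(\zeta,g)=\big((\zeta^{a_j}\kappa_j(g))_{j\in J},\,g\big),\qquad \kappa_j(g)=\big(g(\bar u_j^{1/e})/\bar u_j^{1/e}\big)_e.$$
Thus both cohomology groups with coefficients $\mathbb Z/\ell^\nu$ are $\rho^*E_\nu$, compatibly in $\nu$. Pass to the limit. ∎

**Proof of Theorem 1(a), and of (WM) for $\ell\neq p$.** Write $X=Y_\phi$ by Proposition 2.1. Choose $\phi'$ by Lemma 2.2 and put $X'=Y_{\phi'}$. Proposition 3.1 gives (a). For $\ell\ne p$, (WM) holds for every smooth proper scheme over $k((t))$ [I1]. It holds for $X'$, hence for $X$. ∎

This part uses only $\mathcal Y_U$, whose construction needs Hironaka's theorem but not [ATW].

## 4. Models and resolution

Let $V$ be a discrete valuation ring with uniformizer $\pi$ and arbitrary residue field $k$. Give $\operatorname{Spec}V$ and $\operatorname{Spec}k[[t]]$ the log structures generated by $\pi$ and $t$. Both closed points are then identified with the standard log point $\mathrm{pt}_k$.

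A *log model* is a projective log smooth scheme over $V$ whose log structure is trivial on the generic fibre. It is log regular [K2, 8.2], hence normal with dense generic fibre, and so flat over $V$.

A *twin* of a log model is a log model over $k[[t]]$ together with an isomorphism of the two special fibres as log schemes over $\mathrm{pt}_k$.

**Lemma 4.1.** *Let $\mathcal X$ be a log model with twin $\mathcal X'$.*

(a) *Every log blow-up of $\mathcal X$ has a twin which is a log blow-up of $\mathcal X'$.*

(b) *Let $V\subset V_1$ be an extension of discrete valuation rings, with residue field $k_1$ and $\pi=u\pi_1^e$. Then $\mathcal X_{V_1}$ has as a twin the base change of $\mathcal X'$ along*
$$k[[t]]\to k_1[[t_1]],\qquad t\mapsto\bar u\,t_1^e.$$

*Proof.* (a) A log blow-up is specified by a nowhere empty, locally finitely generated sheaf of ideals in the characteristic monoid $\overline{\mathcal M}=\mathcal M/\mathcal O^\times$. On both models, $\overline{\mathcal M}$ is the direct image of its restriction to the special fibre. So these ideals correspond. Log blow-ups are projective and log étale, commute with base change, and do not change the generic fibre [Ni, §4].

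(b) Both base changes induce the same morphism $\mathrm{pt}_{k_1}\to\mathrm{pt}_k$. ∎

**Proof of Theorem 3(a).** Write $X=Y_\phi$ and choose a matching $\phi'$. These maps define morphisms of log schemes to $B$. The two pullbacks $\mathcal X,\mathcal X'$ of $\mathcal Y$ are log models, and $\mathcal X$ maps to $\mathbb P^c_V$.

The two morphisms $\mathrm{pt}_k\to B$ coincide. Indeed, they agree as maps of schemes, and both send $T_j$ to $(\bar u_j,a_j)\in k^\times\oplus\mathbb N$. Hence $\mathcal X'$ is a twin of $\mathcal X$.

By Nizioł [Ni, §5], log blow-ups transform any noetherian log regular scheme into a regular scheme whose log structure is that of a strict normal crossings divisor. Apply this to $\mathcal X$. The result is the required model, and by Lemma 4.1(a) it still has a twin. ∎

**Proof of Theorem 3(b).** Let $\mathcal X$ be the model just constructed, with special fibre $\sum_{j=1}^b m_jD_j$. The components give a homomorphism $\mathbb N^b\to H^0(\mathcal X,\overline{\mathcal M})$ which locally lifts to a chart. Put
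$$\Delta=\Big\{x\in\mathbb R_{\ge0}^b:\ \sum m_jx_j=1\Big\}.$$

By the Knudsen–Mumford–Waterman theorem, some dilate $e_0\Delta$ is a lattice polytope with a regular unimodular triangulation. The same then holds for $e\Delta$ whenever $e_0\mid e$ ([KKMS, Ch. III]; [HPPS, §4]).

Let $V_1/V$ have such a ramification index $e$. Put
$$\Lambda=\Big\{(x,h)\in\mathbb Z^b\times\mathbb Z:\ \sum m_jx_j=eh\Big\},\qquad C=\{(x,h)\in\Lambda_{\mathbb R}:x\geq0\}.$$
Let $P$ be the monoid of integral linear forms on $\Lambda$ that are nonnegative on $C$. It is the saturated pushout of $\mathbb N^b\leftarrow\mathbb N\xrightarrow{e}\mathbb N$, modulo units. So we have a homomorphism $P\to H^0(\mathcal X_{V_1},\overline{\mathcal M})$ which locally lifts to a chart. It sends $h$ to the class of $\pi_1$.

The slice $h=1$ of $C$ is $e\Delta$. Its triangulation gives a projective subdivision of $C$, that is, the blow-up of an ideal of $P$. Let $\mathcal X_1$ be the corresponding log blow-up of $\mathcal X_{V_1}$.

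Each maximal cone of the subdivision is generated by a basis of $\Lambda$ lying in $h=1$. Hence at each point of the special fibre we have $\overline{\mathcal M}\cong\mathbb N^a$, with $\pi_1\mapsto(1,\dots,1)$. Being log smooth, $\mathcal X_1$ is therefore étale locally smooth over
$$V_1[x_1,\dots,x_a]/(x_1\cdots x_a-\pi_1).$$

The branches through a point are labelled by distinct vertices of the triangulation, and these labels are globally defined. So the components of the special fibre are smooth, and $\mathcal X_1$ is strictly semistable. ∎

**Complement 4.2.** *The model $\mathcal X_1$ has a strictly semistable twin over $k_1[[t_1]]$. The two generic fibres are fibres of $\mathcal Y$ at matching homomorphisms.*

*Proof.* Lemma 4.1 provides the twin. Our verification of strict semistability used only log smoothness and the log special fibre, so it applies to the twin.

The generic fibres come from the composites $A\to V\to V_1$ and $A\to k[[t]]\to k_1[[t_1]]$. These have the same reduction. They send $T_j$ to $u_ju^{a_j}\pi_1^{ea_j}$ and $\bar u_j\bar u^{a_j}t_1^{ea_j}$, so they match. ∎

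**Proof of Theorem 4.** In characteristic $0$, every reduced equidimensional scheme of complexity at most $c$ has a resolution $\tilde X\subset\mathbb P^c\times\mathbb P^a$ that is an isomorphism over the smooth locus and whose Segre image has complexity at most some $c'=c'(c)$. To see this, resolve the generic fibre over each stratum of the space of coefficients, spread out, and use noetherian induction. Put $p_1(c)=p_0(c')$.

Take such a resolution $\tilde X$ of the generic fibre of $\mathcal Z$. Its closure $\mathcal W\subset\mathbb P^c_S\times_S\mathbb P^a_S$ maps to $\mathcal Z$, and is smooth over $S$ outside finitely many closed points.

At each such point $v$, Theorem 3(a) gives a regular projective model of $\tilde X$ over $\mathcal O_{S,v}$. Its morphism to $\mathbb P^{c'}$ factors through $\mathcal W$, by flatness. Spread this model out over a neighbourhood of $v$ that contains no other such point, and over which it is isomorphic to $\mathcal W$ away from $v$. Gluing these models to the smooth part of $\mathcal W\to S$ gives the resolution. ∎

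## 5. Independence of $\ell$, and the case $\ell=p$

Consider a proper strictly semistable scheme over the integers of a local field with residue field $\mathbb F_{p^f}$. The Hyodo–Kato cohomology of its log special fibre is a $(\varphi,N)$-module. This defines a Weil–Deligne representation in which inertia acts trivially and geometric Frobenius acts by $\varphi^f$. We use two known results.

**(A)** This representation is $H^i_p$ of the generic fibre, up to extension of scalars and rescaling of $N$. This is Tsuji's theorem [Ts] in mixed characteristic, and is due to Lazda–Pál [LP, Ch. 5] in equal characteristic.

**(B)** In equal characteristic, the generic fibre satisfies (Ind), including $\ell=p$ [CL, Theorem 5.1].

**Proof of Theorem 1(b).** Put
$$\tau_\ell(\sigma)=\operatorname{Tr}\big(\sigma\mid\operatorname{gr}_j^MH^i_\ell(X)\big).$$
First suppose that $\sigma\in W_K$ maps to a positive power of geometric Frobenius. We use the standard device of passing to a field fixed by $\sigma$; compare [Sa].

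The closed subgroup generated by $\sigma$ is procyclic and surjects onto an open subgroup of $\hat{\mathbb Z}$. It therefore meets inertia trivially, so $\bar K=\bar K^\sigma K^{\rm ur}$. With $e_0$ as in Theorem 3(b), there is thus a finite extension $L\subset\bar K^\sigma$ of $K$ such that $\pi^{1/e_0}\in LK^{\rm ur}$. Then $\sigma\in W_L$, and $e_0$ divides the ramification index of $L/K$. Restriction to $W_L$ does not change the monodromy filtration.

By Complement 4.2, $X_L$ has a strictly semistable model with a strictly semistable twin. Let $X'/L'$ be the generic fibre of the twin. Choose $\sigma'\in W_{L'}$ with the same image as $\sigma$ in the common tame Galois group. Then
$$\tau_\ell(\sigma)=\operatorname{Tr}\big(\sigma'\mid\operatorname{gr}^M_jH^i_\ell(X')\big)\qquad\text{for every }\ell.$$
For $\ell\ne p$ this is Proposition 3.1. For $\ell=p$ it follows from (A), since the log special fibres are isomorphic. By (B), the right side is rational and independent of $\ell$.

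Now let $\sigma$ be arbitrary, and let $\Phi\in W_K$ be a geometric Frobenius element. The case just proved applies to the positive powers of $\Phi$. So the characteristic polynomial of $\Phi$ on $\operatorname{gr}_j^MH^i_\ell(X)$ is rational and independent of $\ell$.

This polynomial has nonzero constant term and gives a linear recurrence for $a\mapsto\tau_\ell(\sigma\Phi^a)$. For large $a$, the terms are rational and independent of $\ell$. Running the recurrence backwards gives the same at $a=0$. This proves (Ind).

Finally, (Ind) transfers (WM) from $\ell\neq p$ to $\ell=p$. ∎

## 6. A fixed prime: proof of Theorem 5

Here the ultraproduct has residue characteristic $p$. We transfer through a coarsening of its valuation, a device also used by Jahnke and Kartas [JK].

**Step 1: a regular base.** Fix $i$. Let $\mathcal F$ be the $i$-th higher direct image of $\mathbb Z_\ell$, modulo torsion, for the universal family over $\mathrm{Hilb}\setminus\Sigma$.

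Take a finite étale cover trivializing $\mathcal F/\ell$. Compactify over $\mathrm{Hilb}$ those of its reduced irreducible components that meet the generic fibre, and blow up the preimage of $\Sigma$. Then apply de Jong's theorem [dJ, 6.5] to obtain a regular alteration with strict normal crossings boundary. This gives a regular projective $\mathbb Z_p$-scheme $B\to\mathrm{Hilb}$ such that:

- every $\bar{\mathbb Q}_p$-point of $\mathrm{Hilb}\setminus\Sigma$ lifts to $B$;
- the preimage of $\Sigma$ is the support of a strict normal crossings divisor $D$;
- $\mathcal F$ has pro-$\ell$ monodromy on $B\setminus D$.

Cover $B$ by finitely many open sets $\operatorname{Spec}A$ on which the components of $D$ have equations $T_1,\dots,T_r$.

Let $\mathcal O$ and $\mathcal O'$ be the valuation rings of $\bar{\mathbb Q}_p$ and $\overline{\mathbb F_p((t))}$, normalized by $v(p)=1$ and $v(t)=1$. Consider a $\mathbb Z_p$-algebra map $\phi$ from $A$ to either ring, with all $\phi(T_j)\ne0$. It defines a smooth projective scheme over a local field. The validity of (WM) for this scheme is unaffected by finite extension of that field.

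**Step 2: whether (WM) holds at $\phi$ depends only on the closed point $x$ to which $\phi$ reduces and on the numbers $v(\phi(T_j))$.**

Apply Abhyankar's lemma to the henselization of $A$ at $x$. The monodromy is pro-$\ell$, hence tame, so $\mathcal F\otimes\mathbb Q_\ell$ gives a representation $E$ of $\Pi=\hat{\mathbb Z}'(1)^J\rtimes G_{k(x)}$. By Grothendieck's monodromy theorem, an open subgroup of $\hat{\mathbb Z}'(1)^J$ acts unipotently. Let $N_j$ be the commuting logarithms attached to the factors.

As in Proposition 3.1, the monodromy operator at $\phi$ is a nonzero multiple of $\sum_j v(\phi(T_j))N_j$. So two maps with the same data define the same filtration $M$ on $E$, and this filtration is stable under $\Pi$.

The group $\hat{\mathbb Z}'(1)^J$ acts through a finite quotient on the semisimplification of $\operatorname{gr}^ME$. Hence any two elements of $\Pi$ with the same image in $G_{k(x)}$ act on it identically after being raised to a suitable common power. Apply this to powers of the two Frobenius elements. It follows that (WM) holds for one map exactly when it holds for the other.

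**Step 3: transfer.** Suppose the theorem fails. Then there are counterexamples $X_w$ with $\delta(X_w)\to0$. We may assume they fail in the same degree $i$ and come from maps $\phi_w:A\to\mathcal O$ with the same $A$. The ideal of $\Sigma$ pulls back into $(T_j)$, so
$$v(\phi_w(T_j))\le\delta(X_w)\longrightarrow0.$$

By the Fontaine–Wintenberger theorem there is an isomorphism $\mathcal O/p\cong\mathcal O'/t$ preserving valuations less than $1$; see [Sc, §3].

Let $\mathfrak O,\mathfrak O'$ be the ultrapowers of $\mathcal O,\mathcal O'$. Let $\mathfrak p,\mathfrak p'$ be the prime ideals of elements whose valuations have positive limit along the ultrafilter. They contain $p$ and $t$ respectively, so
$$\mathfrak O/\mathfrak p\cong\mathfrak O'/\mathfrak p'.$$

The surjection $\mathfrak O'\to\mathfrak O'/\mathfrak p'$ has a ring-theoretic section. Indeed, $\mathfrak O'_{\mathfrak p'}$ contains $\mathbb F_p$ and is a valuation ring with algebraically closed fraction field. A maximal subfield of it is therefore algebraically closed. This subfield maps onto the residue field, since a lift of a transcendental residue would generate a larger subfield. The resulting section carries $\mathfrak O'/\mathfrak p'$ into its preimage, which is $\mathfrak O'$.

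Composing the ultraproduct of the $\phi_w$ with this section gives
$$A/p\longrightarrow\mathfrak O/\mathfrak p\cong\mathfrak O'/\mathfrak p'\longrightarrow\mathfrak O'.$$
Since $A/p$ is finitely presented over $\mathbb F_p$, this map is an ultraproduct of maps $\phi'_w:A/p\to\mathcal O'$.

Choose finitely many generators of $A/p$, including the $T_j$. By construction there is an $\eta\in(0,1)$ such that, for almost all $w$, the maps $\phi_w$ and $\phi_w'$ agree on these generators modulo elements of valuation at least $\eta$. They therefore reduce to the same closed point. Since $v(\phi_w(T_j))<\eta$ for almost all $w$, we also get
$$v(\phi'_w(T_j))=v(\phi_w(T_j)).$$

Now (WM) holds at $\phi_w'$ by [I1]. By Step 2 it holds at $\phi_w$, a contradiction. ∎
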